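\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teor}{Theorem}[section]
\newtheorem{lema}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{fact}[teor]{Fact}
\newtheorem{defin}[teor]{Definition}
\newtheorem{cor}[teor]{Corollary}
\newtheorem{problem}[teor]{Problem}
\newtheorem*{claim}{Claim}

\newcommand{\C}{\mathfrak C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vc}{vc}
\DeclareMathOperator{\SL}{SL}

\title{Quotients of NIP groups are pro-Lie}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the quotient of any group definable in a NIP theory by a $\bigwedge$-definable normal subgroup is a pro-Lie group. We assume neither bounded index, nor stability, nor definable amenability. This follows from a version of the Gleason--Yamabe theorem for arbitrary bi-invariant pseudometrics on NIP groups, in which NIP replaces local compactness and VC dimension bounds the dimension of the Lie group. As an application, we show that $G^{st,0}/G^{st}$ is central in $G/G^{st}$ whenever $G=G^{00}$, and that $G^{st}=G^{st,0}$ whenever $G$ has finite exponent. So the example asked for in \cite[Problem 5.5]{KP} does not exist. We also exhibit a group, hyperdefinable in infinitely many variables in a real closed field, which is not pro-Lie.
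\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group definable in a monster model $\C$, and let $H$ be a $\bigwedge$-definable normal subgroup. There are two classical situations in which the structure of $G/H$ is understood. If the theory is stable, then $H$ is an intersection of definable subgroups by a theorem of Hrushovski \cite[Ch.~1, Lemma 6.18]{Pil}, so $G/H$ is an inverse limit of discrete groups. If $H$ has bounded index, then $G/H$ is compact, and hence an inverse limit of compact Lie groups. The second observation underlies the theory of $G/G^{00}$.

In NIP theories there are canonical quotients of neither kind. Haskel and Pillay \cite{HP} showed that $G$ has a smallest $\bigwedge$-definable subgroup $G^{st}$ with stable quotient. They compared it with $G^{st,0}$, the intersection of the definable subgroups with stable quotient. Krupi\'nski and Portillo \cite{KP} proved that, in a saturated extension of $(\R,+,[0,1])$, the group $G^{st}$ consists of the infinitesimals, while $G^{st,0}=G^{00}=G$. They asked for an example of finite exponent with $G^{00}\ne G^{st}\ne G^{st,0}$.

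The quotient in their example is a Lie group with identity component $\R$ and unboundedly many components. The aim of this paper is to show that Lie groups account for all quotients of NIP groups.

\begin{defin}
We equip $G/H$ with the group topology whose basic neighbourhoods of the identity are the images of the definable sets $U$ with $H\subseteq U\subseteq G$.
\end{defin}

For bounded index this is the logic topology. In general it is the topology of $G/H$ as a metric structure in continuous logic. Our Lie groups are real and finite-dimensional, with any number of components. A topological group is \emph{pro-Lie} if it is isomorphic to a closed subgroup of a product of Lie groups or, equivalently, to an inverse limit of Lie groups \cite{HM}.

\begin{teor}\label{main}
Let $G$ be definable in a monster model of a NIP theory, and let $H$ be a $\bigwedge$-definable normal subgroup. Then $G/H$ is a pro-Lie group.
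\end{teor}

We deduce this from a local statement which needs no saturation. A \emph{length} on $G$ is a function $|\cdot|\colon G\to[0,\infty)$ with $|e|=0$, $|g^{-1}|=|g|$ and $|gh|\le|g|+|h|$. It defines the pseudometric $|gh^{-1}|$. It is \emph{invariant} if it is constant on conjugacy classes. For a family of sets $\T$, let $\vc^*(\T)$ be its dual VC dimension, i.e.\ the largest number of Boolean independent members of $\T$.

\begin{teor}\label{local}
Let $G$ be a group definable in a NIP structure, let $|\cdot|$ be any invariant length on $G$, and let $D\subseteq G$ be a definable set containing $\{g:|g|\le1\}$. Then there are a Lie group $L$, a $|\cdot|$-continuous homomorphism $\pi\colon G\to L$ with dense image, and a neighbourhood $W$ of the identity in $L$ such that
$$\pi^{-1}[W]\subseteq D^2\qquad\text{and}\qquad \dim L\le\vc^*(\{aDb:a,b\in G\}).$$
\end{teor}

The length is not required to be definable in any sense. Both theorems are proved in Section \ref{sec:lie}. One consequence is that Hrushovski's theorem holds under NIP with $\bigvee$-definable subgroups, up to a bounded error centralized by $G^{00}$.

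\begin{cor}\label{vee}
In Theorem \ref{main}, let $H^\vee$ be the intersection of the groups $\langle U\rangle$, where $U\supseteq H$ is definable. Then $H^\vee/H$ is bounded and $[G^{00},H^\vee]\le H$.
\end{cor}

In Section \ref{sec:stable}, we return to stable quotients and obtain the following.

\begin{teor}\label{stable}
Let $G$ be definable in a monster model of a NIP theory.
\begin{enumerate}
\item $G^{st}$ is an intersection of definable approximate subgroups.
\item If $G$ has finite exponent, then $G^{st}=G^{st,0}$.
\item If $G=G^{00}$, then $G^{st,0}/G^{st}$ is central in $G/G^{st}$.
\end{enumerate}
\end{teor}

Hrushovski's Lie model theorem \cite{Hr1}, and its hyperdefinable and NIP versions \cite{RF,CoP}, obtain local compactness from a measure or from a covering hypothesis. Here neither is given, and the main task is to derive local compactness from NIP. The closest result in this direction that we know is due to Bourneuf, Kiladjian and Thomass\'e \cite{BKT}. They show that near and far pairs on spheres of growing dimension cannot be separated by relations of bounded VC dimension, which excludes infinite-dimensional Hilbert spaces as quotients. Our dimension bound is in the spirit of Hrushovski's finite-dimensionality theorem for measures in NIP theories \cite{Hr2}.

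The proof has three steps. First, we average two-sided translates of $D$ to get a uniformly continuous function. Sampling was used for a similar purpose by Sisask \cite{Sis} in the presence of Haar measure. That two-sided translations can compensate for non-amenability is familiar from the Solecki submeasure \cite{Ban}. Second, we pass to a coarser length for which a ball of the first length is totally bounded. Third, we use honest definitions \cite{CS} to cover small balls of both lengths by uniformly definable sets of small diameter. Local compactness then follows from NIP for the products of two such sets.

Non-amenability is a real obstacle. In Proposition \ref{euler}, we use the Euler cocycle of $\SL_2$ to show that Theorem \ref{main} fails for general hyperdefinable groups.

\section{Some facts about NIP families}\label{sec:facts}

We say that a set $T$ \emph{splits} $X$ if it meets $X$ and does not contain it. Sets are identified with their indicator functions. Passing to the pointwise closure of a family does not change its traces on finite sets, so it does not change $\vc^*$. The following are the VC theorem (see \cite[Ch.~6]{Sim}), Haussler's packing lemma \cite{Hau}, and Matou\v{s}ek's $(p,q)$-theorem \cite{Mat}.

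\begin{fact}\label{vc}
Let $\T$ be a family of subsets of $X$ with $d=\vc^*(\T)$ finite.
\begin{enumerate}
\item For each $\eps>0$ there is $m$ such that every finitely supported probability measure on $X$ is within $\eps$, on all members of $\T$, of the average of $m$ point masses from its support. The same holds for the dual family.
\item Let $\nu$ be a finitely supported probability measure on $\T$. If each two-element subset of $X_0\subseteq X$ is split with $\nu$-probability at least $\eps\in(0,1]$, then $|X_0|\le C_d\,\eps^{-d}$, where $C_d$ depends only on $d$.
\item Let $q$ exceed the VC dimension of $\T$, and let $m\ge q$. Suppose that any sequence of $m$ points of $X$ has $q$ terms lying in one member of $\T$. Then there is $n$ such that every finite subset of $X$ is covered by $n$ members of $\T$.
\end{enumerate}
\end{fact}

An \emph{instance} of $\varphi(x,y)$ in $M$ is a set $\varphi(M,b)$ with $b$ from $M$. The pointwise limits of instances are exactly the sets $\varphi(M,b)$ with $b$ from an elementary extension, which are called \emph{externally definable}. Let $M^{Sh}$ be the expansion of $M$ by all externally definable sets.

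\begin{fact}\label{ext}
Assume NIP.
\begin{enumerate}
\item \cite{Sh} $M^{Sh}$ has NIP, and its definable sets are the externally definable sets of $M$.
\item \cite[Theorem 11]{CS} For each $\varphi(x,y)$ there is $\theta(x,z)$ such that, for every model $M$, every $b$ in an elementary extension, and every finite $X\subseteq\varphi(M,b)$, some instance $A$ of $\theta$ in $M$ satisfies $X\subseteq A\subseteq\varphi(M,b)$.
\end{enumerate}
\end{fact}

We also need a standard consequence of the Gleason--Yamabe theorem.

\begin{fact}[\cite{GM}]\label{gy}
In a locally compact group whose topology is given by a bi-invariant metric, every neighbourhood of the identity contains a compact normal subgroup with Lie quotient.
\end{fact}

We will mostly use NIP through the next lemma, a variant of the usual extraction of an ict-pattern.

\begin{lema}\label{box}
Let $\T$ be a family of subsets of $X$ with $\vc^*(\T)<k$, and let $n\ge1$, $q\ge2$. If $m$ is large enough in terms of $k,n,q$, then there is no map $x\colon S_1\times\dots\times S_k\to X$, with all $|S_i|=m$, satisfying:
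\begin{itemize}
\item[$(*)$] for each $i$ and each $q$-element $I\subseteq S_i$ there are $n$ members of $\T$ such that, however the coordinates $s_j$ $(j\ne i)$ are fixed, one of them splits $\{x(\bar s):s_i\in I\}$.
\end{itemize}
\end{lema}

\begin{proof}
Let $T_{i,I,l}$, $l\le n$, witness $(*)$. Order each $S_i$, and write $I(p)$ for the $p$-th element of $I$. Colour a tuple $(I_1,\dots,I_k)$ of $q$-element sets by the set of all $(i,l,p_1,\dots,p_k)$ such that
$$x(I_1(p_1),\dots,I_k(p_k))\in T_{i,I_i,l}.$$
By the product Ramsey theorem, the colour is constant on the subsets of some $S_i'\subseteq S_i$ of size $2q-1$.

The middle element of $S_j'$ can occupy any position in $I_j$, and $T_{i,I_i,l}$ does not depend on $I_j$ for $j\ne i$. Hence, for given $i$ and $l$, the truth of the displayed condition depends only on $p_i$. By $(*)$, for each $i$ there is $l_i$ for which it is not constant. So, for any fixed $I_i\subseteq S_i'$, the $k$ sets $T_{i,I_i,l_i}$ are Boolean independent, a contradiction.
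\end{proof}

\section{Averages of translates}\label{sec:averages}

In this section and the next, $G$ is a group definable in a NIP structure $M$, and $D\subseteq G$ is definable. We name the parameters of $G$ and $D$. Let $\D$ be the pointwise closure of $\{aDb:a,b\in G\}$, and put $d:=\vc^*(\D)$. Let $\F\subseteq[0,1]^G$ be the pointwise closed convex hull of $\D$. Both $\D$ and $\F$ are compact and closed under left and right translations.

For $f\in\F$ define two lengths
$$\ell_f(g):=\sup_y|f(gy)-f(y)|,\qquad \|g\|_f:=\sup_{x,y}|f(xgy)-f(xy)|=\sup_h\ell_f(g^h).$$
The second is invariant, and $f$ is $1$-Lipschitz for it. Put $B_f(r):=\{g:\|g\|_f\le r\}$.

\begin{lema}\label{approx}
For each $\eps>0$ there is $n(\eps)$ such that every $f\in\F$ is uniformly within $\eps$ of an average of $n(\eps)$ members of $\D$. Moreover, between any two balls about $e$ of distinct positive radii, for $\|\cdot\|_f$ or for $\ell_f$, there is an externally definable set.
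\end{lema}

\begin{proof}
For finite convex combinations, the first assertion is the dual form of Fact \ref{vc}(1). It passes to pointwise limits because $\D^{n(\eps)}$ is compact. If $f'$ is such an average, then $\ell_{f'}$ and $\|\cdot\|_{f'}$ take finitely many values and are definable in $M^{Sh}$. They are within $2\eps$ of $\ell_f$ and $\|\cdot\|_f$, which gives the second assertion.
\end{proof}

The next lemma holds in every group, and it is our substitute for amenability.

\begin{lema}\label{merge}
For all $m$ and $\eps>0$ there is $K$ with the following property. Let $(z_i,z_i')$, $i\le m$, be pairs at distance at most $\delta$ for an invariant length. Then there is a list of at most $K$ pairs $(a_j,b_j)$, with $|a_j|,|b_j|\le K\delta$, such that for each $i$ the distributions of $a_jz_ib_j$ and $a_jz_i'b_j$, for uniformly random $j$, are within $\eps$ in $\ell^1$.
\end{lema}

\begin{proof}
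We use induction on $m$, starting from the list $(e,e)$ for $m=0$. Take a list for the first $m-1$ pairs, with constant $K$. Write the set of all $a_jz_mb_j$ and $a_jz_m'b_j$ as $Sz_m$. Then $|S|\le2K$, and the elements of $S$ have length at most $(2K+1)\delta$.

Fix an integer $t\ge8K/\eps^2$. Choose $h_1,\dots,h_t\in S$ and $l\in\{1,\dots,t\}$ uniformly and independently, and put
$$a:=h_1\cdots h_{l-1},\qquad b:=z_m^{-1}h_{l+1}\cdots h_tz_m.$$
For $s\in S$ we have $a(sz_m)b=h_1\cdots h_{l-1}\,s\,h_{l+1}\cdots h_tz_m$. The law of the word $(h_1,\dots,h_{l-1},s,h_{l+1},\dots,h_t)$ has density $|S|N_s/t$ with respect to the uniform measure on $S^t$, where $N_s$ counts the occurrences of $s$. This density has mean $1$ and variance at most $|S|/t$. So the law is within $\sqrt{2K/t}\le\eps/2$ of the uniform one.

Thus the distributions of $azb$, for $z\in Sz_m$, are within $\eps$ of each other. The list of all $(aa_j,b_jb)$, indexed by $(j,l,h_1,\dots,h_t)$, therefore works for the last pair. It still works for the earlier pairs, since applying an independent random map does not increase $\ell^1$-distance. Its size, and the lengths of its entries divided by $\delta$, are bounded in terms of $K$ and $\eps$.
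\end{proof}

\begin{prop}\label{smooth}
Let $|\cdot|$ be an invariant length whose closed unit ball is contained in $D$. Then there is a uniformly continuous $f\in\F$ such that $f(e)=1$ and $f$ vanishes outside $D^2$.
\end{prop}

\begin{proof}
For $f\in\F$ and $r>0$, let $\F(f,r)$ be the closed convex hull of the functions $x\mapsto f(axb)$ with $|a|,|b|\le r$.

\begin{claim}
For each $\eps>0$ there are $\delta>0$ and $f'\in\F(f,r)$ such that $f'(z)-f'(z')\le3\eps$ whenever $z,z'$ are at distance at most $\delta$.
\end{claim}

\begin{proof}[Proof of the claim]
Take $m$ from Fact \ref{vc}(1) for the family of all sets $E\times G$ and $G\times E$ with $E\in\D$. Take $K$ from Lemma \ref{merge}, and put $\delta:=r/K$.

Let $P$ be a finite set of pairs at distance at most $\delta$, and $\mu$ a probability measure on $P$. There are $(z_i,z_i')\in P$, $i\le m$, whose empirical measure approximates both marginals of $\mu$ within $\eps$ on $\D$, and hence on $\F$. Apply Lemma \ref{merge} to these pairs, and let $f_\mu(x)$ be the average of the $f(a_jxb_j)$. Then $f_\mu\in\F(f,r)$ and
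$$\int\big(f_\mu(z)-f_\mu(z')\big)\,d\mu(z,z')\le3\eps.$$
By the minimax theorem, a single $f'\in\F(f,r)$ satisfies the required inequality on all of $P$. Since $\delta$ does not depend on $P$, the claim follows by compactness of $\F(f,r)$.
\end{proof}

Start with $f_0:=1_D$, and choose $f_j\in\F(f_{j-1},2^{-j-1})$ and $\delta_j$ by the claim with $\eps=1/j$. The inequality obtained at stage $j$ is preserved by two-sided translations, convex combinations and limits. So any cluster point $f$ of $(f_j)$ is uniformly continuous, and $f\in\F(1_D,1/2)$. Finally, let $|a|,|b|\le1/2$. Then $ab\in D$, and $axb\in D$ implies $x=(axb)\cdot b^{-1}(a^{-1})^x\in D^2$. This gives the other two properties.
\end{proof}

We now produce a totally bounded ball.

\begin{prop}\label{precompact}
For every $f\in\F$ there are $F\in\F$ and $\rho>0$ such that $\sup|F-f|\le1/10$, $\|\cdot\|_F\le\|\cdot\|_f$, and $B_f(\rho)$ is totally bounded for $\|\cdot\|_F$.
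\end{prop}

\begin{proof}
We first obtain total boundedness for $\ell_F$. Put $k:=d+1$ and $f_0:=f$, and fix a non-principal ultrafilter on $\omega$. Suppose that $1\le i\le k$, that $f_{i-1}$ is defined, and that no ball $B_f(\rho)$ is totally bounded for $\ell_{f_{i-1}}$. Put
$$\delta_i:=\min(1,\eta_1,\dots,\eta_{i-1})/(10k).$$
Choose $\eta_i>0$, elements $b_{i,s}\in B_f(\delta_i)$ for $s<\omega$, and elements $y_{i,s,s'}$ for $s<s'$, such that
$$|f_{i-1}(b_{i,s}\,y_{i,s,s'})-f_{i-1}(b_{i,s'}\,y_{i,s,s'})|>\eta_i.$$
Let $f_i(x):=\lim_sf_{i-1}(b_{i,s}x)$ along the ultrafilter. Each $f_i$ is a pointwise limit of functions $x\mapsto f(ax)$ with $\|a\|_f\le1/10$. Hence $f_i\in\F$, $\sup|f_i-f|\le1/10$ and $\|\cdot\|_{f_i}\le\|\cdot\|_f$.

Suppose that all $k$ steps can be carried out. Let $\eta:=\min_i\eta_i$, and take $m$ from Lemma \ref{box} for $n=n(\eta/4)$ and $q=2$. Choose $m$-element sets $S_k,S_{k-1},\dots,S_1\subseteq\omega$, in this order, so that
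$$|f_{j-1}(b_{j,t}w)-f_j(w)|\le\eta/(10k)\qquad(t\in S_j)$$
for each of the finitely many $w=b_{j+1,s_{j+1}}\cdots b_{i,s_i}y_{i,s,s'}$, where $i>j$, $s_l\in S_l$, and $s<s'$ are in $S_i$.

Put $x(\bar s):=b_{1,s_1}\cdots b_{k,s_k}$. Fix $s<s'$ in $S_i$, and let $y:=y_{i,s,s'}$. Deleting the factors of $x(\bar s)$ after the $i$-th changes $f(x(\bar s)y)$ by at most $\eta_i/10$. Applying the last inequality for $j=1,\dots,i-1$, we get
$$|f(x(\bar s)y)-f_{i-1}(b_{i,s_i}y)|\le\eta_i/5.$$
So changing $s_i$ from $s$ to $s'$ changes $f(x(\bar s)y)$ by more than $\eta/2$, whatever the other coordinates are. One of the $n(\eta/4)$ sets whose average approximates $x\mapsto f(xy)$ must then split the two points. This contradicts Lemma \ref{box}. Hence, for some $F=f_i$ and $\rho>0$, the ball $B_f(\rho)$ is totally bounded for $\ell_F$.

The passage to $\|\cdot\|_F$ follows the argument of Baldwin and Saxl \cite{BS}. Suppose that there are $\eta>0$, $g_s\in B_f(\rho)$ and $h_{s,s'}\in G$ with $\ell_F((g_sg_{s'}^{-1})^{h_{s,s'}})>\eta$ for all $s<s'<\omega$. Choose an externally definable $O$ with
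$$\{\ell_F\le\eta/3\}\subseteq O\subseteq\{\ell_F\le\eta/2\}.$$
By Fact \ref{ext}(1), there is $p$ such that no $p$ conjugates of $O$ are Boolean independent. Partition the conjugation-invariant set $B_f(\rho)$ into finitely many pieces of $\ell_F$-diameter at most $\eta/(3p)$. By Ramsey's theorem we may assume that, for $t\notin[s,s']$, the piece containing $g_t^{h_{s,s'}}$ depends only on whether $t<s$ or $t>s'$.

For $i<p$ put $c_i:=g_{2i}g_{2i+1}^{-1}$ and $h_i:=h_{2i,2i+1}$. Then $\ell_F(c_i^{h_i})>\eta$, and $\ell_F(c_j^{h_i})\le\eta/(3p)$ for $j\ne i$. So for every $I\subseteq\{0,\dots,p-1\}$, the element $(\prod_{j\in I}c_j)^{h_i}$ lies in $O$ exactly when $i\notin I$. This contradicts the choice of $p$.
\end{proof}

\section{Uniformly definable sets of small diameter}\label{sec:small}

Proposition \ref{precompact} involves two different lengths, so it does not yet give local compactness: the same happens for two norms related by a compact operator. The goal of this section is to close that gap. The sets given by Lemma \ref{approx} become more complicated as the radii decrease, and we first replace them by instances of one formula.

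Given a formula $\psi$, call $X\subseteq G$ \emph{$(f,\eps)$-fine} if each finite subset of $X$ is contained in an instance $A\subseteq G$ of $\psi$ of $\|\cdot\|_f$-diameter at most $\eps$.

\begin{prop}\label{fine}
There is a formula $\psi$ in the language of $M$, depending only on $G$ and $D$, with the following property. For all $f\in\F$ and $\eps>0$ there is $\delta>0$ such that $B_f(\delta)$ is a finite union of $(f,\eps)$-fine sets.
\end{prop}

\begin{proof}
Let $\varphi(g,x,y;a,b,c)$ say that all six variables lie in $G$ and that $xDy$ splits $\{agb,acb\}$. Take $\theta(g,x,y;z)$ for $\varphi$ from Fact \ref{ext}(2), and put
$$\chi(g;z):=\ g\in G\wedge\neg\exists x\exists y\,\theta(g,x,y;z).$$
Let $\psi$ be given by Fact \ref{ext}(2) for $\chi$. Fix $q\ge2$ larger than the VC dimension of $\psi$.

Let $M^*\succ M^{Sh}$ be a monster model, and write $X^*$ for the extension of an externally definable set $X$. Given $f\in\F$, extend the averages from Lemma \ref{approx} to $G^*$, and let $f^*$ be their uniform limit. Put
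$$N:=\{g\in G^*: f^*(xgy)=f^*(xy)\text{ for all }x,y\in G^*\}.$$
This is a normal subgroup. If $O_n$ is an externally definable set between $B_f(1/(2n))$ and $B_f(1/n)$, then $N=\bigcap_nO_n^*$, by the approximation in the proof of Lemma \ref{approx}.

\begin{claim}
If $(g_s)_{s\ge1}$ is an $M$-indiscernible sequence in $N$, then some instance $A$ of $\psi$ in $M^*$ satisfies $\{g_1,\dots,g_q\}\subseteq A\subseteq Ng_1$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $\D^*$ be the pointwise closure of the family of two-sided translates of $D^*$ in $G^*$. Then $\vc^*(\D^*)=d$. For $E\in\D$, the set $E^*$ agrees with a translate of $D^*$ on each finite set, by elementarity. So $E^*$ and its two-sided translates belong to $\D^*$.

For $E\in\D^*$, let $Z_E$ be the set of $(a,b)\in N\times N$ such that $E$ does not split $\{ag_sb:s\le q\}$. Suppose that some $n$ of the sets $Z_E$ have empty intersection. Applying automorphisms, for each $q$-element set $I$ of indices we get $n$ members of $\D^*$ such that, for all $a,b\in N$, one of them splits $\{ag_sb:s\in I\}$. Then $x(\bar s):=g_{s_1}\cdots g_{s_{d+1}}$ contradicts Lemma \ref{box}. So there is an ultrafilter $\mathcal U$ on $N\times N$ containing all the $Z_E$.

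Let $M'\succ M^*$ be $|M^*|^+$-saturated. The members of $\D^*$ are exactly the traces on $G^*$ of the two-sided translates of $D(M')$. Let $(a',b')$ realize the limit type of $\mathcal U$ over $M'$, and put
$$Y':=\{g\in G(M'):\neg\varphi(g,x,y;a',b',g_1)\text{ for all }x,y\text{ in }M'\}.$$
By the choice of $\theta$, each finite subset of the complement of $Y'$ lies in an instance of $\exists x\exists y\,\theta$ disjoint from $Y'$. So $Y'$ is a pointwise limit of instances of $\chi$, and $Y:=Y'\cap G^*$ has the form $\chi(M^*,z)$ for an external $z$. The choice of $\mathcal U$ gives $g_1,\dots,g_q\in Y$. Hence there is an instance $A$ of $\psi$ in $M^*$ with $\{g_1,\dots,g_q\}\subseteq A\subseteq Y$.

It remains to check that $Y\subseteq Ng_1$. Let $g\in Y$ and $x,y\in G^*$. Given finitely many members of $\D^*$, for $\mathcal U$-almost all $(a,b)$ none of them splits $\{agb,ag_1b\}$. The function $w\mapsto f^*(xwy)$ is a uniform limit of averages of members of $\D^*$, and it is constant on cosets of $N$. Therefore $f^*(xgy)=f^*(xg_1y)$, so $g\in Ng_1$.
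\end{proof}

Choose an externally definable $O$ between $B_f(\eps/2)$ and $B_f(\eps)$, and call an instance $A\subseteq G$ of $\psi$ \emph{good} if $AA^{-1}\subseteq O$. This is a first order condition in $M^{Sh}$. There are $\delta>0$ and $m$ such that any sequence of $m$ points of $B_f(\delta)$ has $q$ terms in one good instance. Indeed, otherwise Ramsey's theorem and compactness give an $M$-indiscernible sequence in $N$ with no $q$ terms in a good instance. As $N\subseteq O^*$, this contradicts the claim.

By Fact \ref{vc}(3), there is $n$ such that each finite subset of $B_f(\delta)$ has an $n$-colouring whose classes lie in good instances. By compactness of the space of colourings, $B_f(\delta)$ has an $n$-colouring whose classes are $(f,\eps)$-fine.
\end{proof}

We fix such a $\psi$. Adding a parameter, we may assume that its instances are closed under left translations.

\begin{prop}\label{cover}
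Let $f,F,\rho$ be as in Proposition \ref{precompact}, and let $C(t)$ be the $\|\cdot\|_F$-closure of $B_f(t)$ in $G$. Then there is $r\in(0,\rho]$ such that, for every $t>0$, finitely many translates of $C(t)$ cover $B_f(r)$.
\end{prop}

\begin{proof}
Suppose not. The products $AA'$ of two instances of $\psi$ contained in $G$ form a uniformly definable family $\T$. Fix $k>\vc^*(\T)$.

Put $r_k:=\rho/k$, and proceed downwards for $i=k,\dots,1$. Choose $0<t_i\le r_i$ such that no finite number of translates of $C(t_i)$ covers $B_f(r_i)$. Then choose $0<r_{i-1}\le t_i$ such that $B_f(kr_{i-1})$ is a finite union of $(f,t_i)$-fine sets. Let $n$ bound the number of sets in each of these unions, and take $m$ from Lemma \ref{box} with $q=2$. For each $i$ choose $b_{i,s}\in B_f(r_i)$, $s<\omega$, with
$$b_{i,s'}b_{i,s}^{-1}\notin C(t_i)\qquad(s\ne s').$$

Now put $J_0:=\omega$, and proceed upwards for $i=1,\dots,k$. Let $S_i$ consist of the first $m$ elements of $J_{i-1}$. Since $S_i$ is finite, there is $\eps_i>0$ such that
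\begin{equation}\label{far}
b_{i,s'}b_{i,s}^{-1}\notin B_f(t_i)B_F(\eps_i)\qquad(s\ne s'\text{ in }S_i).
\end{equation}
By total boundedness and Proposition \ref{fine} for $F$, the ball $B_f(\rho)$ is a finite union of $(F,\eps_i)$-fine sets. Ramsey's theorem gives an infinite $J_i\subseteq J_{i-1}\setminus S_i$ such that one of these sets contains all products $b_{i+1,s_{i+1}}\cdots b_{k,s_k}$ with $s_{i+1}<\dots<s_k$ in $J_i$.

Put $x(\bar s):=b_{1,s_1}\cdots b_{k,s_k}$ for $\bar s\in S_1\times\dots\times S_k$. Fix $i$, and write $x(\bar s)=u\,b_{i,s_i}v$, where $u$ is the product of the first $i-1$ factors. The finitely many possible $u$ lie in $B_f(kr_{i-1})$, so they are covered by instances $A_1,\dots,A_n$ of $\|\cdot\|_f$-diameter at most $t_i$. All possible $v$ lie in one instance $A'$ of $\|\cdot\|_F$-diameter at most $\eps_i$.

Let $s\ne s'$ be in $S_i$. We check that the $n$ sets $A_lb_{i,s}A'\in\T$ witness $(*)$. Given $u$ and $v$, choose $l$ with $u\in A_l$. Then $ub_{i,s}v\in A_lb_{i,s}A'$. If $ub_{i,s'}v=u'b_{i,s}v'$ with $u'\in A_l$ and $v'\in A'$, then
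$$b_{i,s'}b_{i,s}^{-1}=u^{-1}u'\cdot b_{i,s}(v'v^{-1})b_{i,s}^{-1}\in B_f(t_i)B_F(\eps_i),$$
contrary to \eqref{far}. So $(*)$ holds, which contradicts Lemma \ref{box}.
\end{proof}

\section{Lie quotients}\label{sec:lie}

We can now prove the main results.

\begin{proof}[Proof of Theorem \ref{local}]
Take $f$ from Proposition \ref{smooth}, $F$ from Proposition \ref{precompact}, and $r$ from Proposition \ref{cover}. Uniform continuity of $f$ means that $\|g\|_f\to0$ as $|g|\to0$.

\emph{A locally compact group.} Let $\iota\colon G\to\widehat G$ be the Hausdorff completion for $\|\cdot\|_F$. It is a group, since the length is invariant. Let $\widehat C(t)$ be the closure of $\iota[B_f(t)]$. These sets are symmetric and conjugation-invariant, $\widehat C(t)\widehat C(t')\subseteq\widehat C(t+t')$, and $\widehat C(1)=\widehat G$. So
$$\lambda(x):=\inf\{t>0:x\in\widehat C(t)\}$$
is an invariant length on $\widehat G$, with $\|x\|_F\le\lambda(x)$ and $\lambda(\iota g)\le\|g\|_f$.

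By Proposition \ref{cover}, $\widehat C(r)$ is totally bounded for $\lambda$. It is also complete for $\lambda$. Indeed, a $\lambda$-Cauchy sequence in it converges for $\|\cdot\|_F$, and then for $\lambda$ because the sets $\widehat C(t)$ are $\|\cdot\|_F$-closed. Thus $(\widehat G,\lambda)$ is locally compact. Let $L_0$ be the closure of $\iota[G]$ in it. Then $\iota\colon G\to L_0$ is $|\cdot|$-continuous, and $F$ induces a $1$-Lipschitz function on $(L_0,\lambda)$, still denoted by $F$.

\emph{A Lie group.} By Fact \ref{gy}, there is a compact normal subgroup $K\subseteq\{\lambda\le1/10\}$ of $L_0$ with $L_0/K$ a Lie group. Put $\bar F(x):=\int_KF(xk)\,dk$ and
$$K':=\{x\in L_0:\bar F(zxy)=\bar F(zy)\text{ for all }z,y\in L_0\}.$$
This is a closed normal subgroup containing $K$. So $L:=L_0/K'$ is a Lie group, and $\bar F$ is a continuous function on $L$. Let $\pi\colon G\to L$ be induced by $\iota$. Since $|\bar F\circ\pi-f|\le1/5$, the set $W:=\{\bar F>1/2\}$ is a neighbourhood of the identity with $\pi^{-1}[W]\subseteq\{f>0\}\subseteq D^2$.

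\emph{The dimension.} Consider the continuous functions on $L_0$, or on $L$, whose pullbacks to $G$ lie in $\F$. The image of $G$ is dense, and $\F$ is closed and convex. So this class is closed under two-sided translations and under averaging translates against compactly supported probability measures. Hence it contains $\bar F$ and all the functions
$$\Phi_{\alpha,y}(x):=\int_L\bar F(zxy)\alpha(z)\,dz=\int_L\bar F(zy)\alpha(zx^{-1})\,dz,$$
where $y\in L$, $dz$ is right Haar measure, and $\alpha$ is a smooth compactly supported probability density. These functions are smooth.

Suppose that a tangent vector $X$ at the identity annihilates all of them. Since $\Phi_{\alpha,y}(x\exp tX)=\Phi_{\alpha,(\exp tX)y}(x)$, each $\Phi_{\alpha,y}(\exp tX)$ is constant in $t$. So $\bar F(z(\exp tX)y)=\bar F(zy)$ for all $z,y,t$, and $X=0$ by the definition of $K'$.

Thus, if $n:=\dim L>0$, some $n$ of these functions $\Phi_1,\dots,\Phi_n$ form a chart at the identity. By density, there is $c>0$ such that for all small $\eps$ there is a finite $X_0\subseteq G$ of size at least $c\eps^{-n}$, any two points of which differ by more than $\eps$ in some $\Phi_j\circ\pi$. Approximate $\Phi_j\circ\pi$ on $X_0$ by $g\mapsto\nu_j(\{E\in\D:g\in E\})$, where $\nu_j$ is a finitely supported probability measure. The average of the $\nu_j$ splits each pair from $X_0$ with probability at least $\eps/n$. By Fact \ref{vc}(2), $c\eps^{-n}\le C_d(n/\eps)^d$ for all small $\eps$. Hence $n\le d$.
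\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $U\supseteq H$ be definable. The intersection of all conjugates of a definable superset of $H$ is again a definable superset of $H$. So, by compactness, there are definable, symmetric, conjugation-invariant sets $D_n\supseteq H$ with $D_0^2\subseteq U$ and $D_{n+1}^3\subseteq D_n$. The Birkhoff--Kakutani construction gives an invariant length whose closed unit ball lies in $D_0$, and each of whose balls contains some $D_n$.

Theorem \ref{local}, for $D:=D_0$, yields a continuous homomorphism $\pi_U$ from $G/H$ to a Lie group $L_U$, such that the preimage of some neighbourhood of the identity lies in the image of $U$. Letting $U$ range over a small base of neighbourhoods, we get a topological embedding of $G/H$ in $\prod_UL_U$.

The image is closed because $G/H$ is complete. Indeed, given a Cauchy filter, choose $g_U$ so that the image of $g_UU$ belongs to it. By saturation, the sets $g_UUH$ have a common point, and its coset is a limit of the filter.
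\end{proof}

\begin{proof}[Proof of Corollary \ref{vee}]
Each $\pi_U$ maps $H^\vee/H$ into the identity component of $L_U$, which has cardinality at most $2^{\aleph_0}$. So the normal subgroup $H^\vee/H$ is bounded. Its centralizer in $G$ therefore has bounded index. This centralizer is $\bigwedge$-definable over a set of representatives and the parameters of $H$, so it contains $G^{00}$.
\end{proof}

Theorem \ref{main} does not extend to all hyperdefinable groups. Our example uses the cocycle with which Conversano and Pillay \cite{CP} separated $G^{00}$ from $G^{000}$; see also \cite{GK}.

\begin{prop}\label{euler}
In a monster real closed field $R$, there is a hyperdefinable group in countably many variables which is not pro-Lie.
\end{prop}

\begin{proof}
There is a semialgebraic normalized cocycle $c\colon\SL_2\times\SL_2\to\mathbb Z$ with finite image which, over $\R$, defines the universal cover $\widetilde{\SL_2}(\R)$. Let $\mu$ be the group of infinitesimals of $R$. Give $K:=\SL_2(R)^\omega\times R/\mu$ the multiplication
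$$(g,z)(g',z'):=\Big(gg',\ z+z'+\sum_n2^{-n}c(g_n,g_n')\Big).$$
This is a hyperdefinable group. Its basic neighbourhoods of the identity are given by $g_0=\dots=g_n=e$ and $|z|<1/n$.

Let $\pi$ be a continuous homomorphism from $K$ to a Lie group. Let $\Gamma_n$ be generated by the $(g,0)$ with $g_i=e$ for all $i\ne n$. It is a central extension of $\SL_2(R)$. For large $n$, it is mapped into the identity component, so $\Gamma_n\cap\ker\pi$ has index at most $2^{\aleph_0}$ in $\Gamma_n$. The proper normal subgroups of $\SL_2(R)$ are finite, so $\Gamma_n\cap\ker\pi$ projects onto $\SL_2(R)$. Hence $\pi[\Gamma_n]$ is abelian.

The subgroup $\SL_2(\R)\times2^{-n}\mathbb Z$, placed in coordinate $n$, is a copy of the perfect group $\widetilde{\SL_2}(\R)$. So it lies in $[\Gamma_n,\Gamma_n]\le\ker\pi$. Thus the nontrivial element $(e,1)$ is killed by every continuous homomorphism to a Lie group.
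\end{proof}

\begin{problem}
Does Theorem \ref{main} hold for $\bigwedge$-definable groups, or for hyperdefinable groups, in finitely many variables?
\end{problem}

Our proof does not cover these cases, because Proposition \ref{fine} uses quantifiers over $G$.

\section{How far is $G^{st}$ from $G^{st,0}$?}\label{sec:stable}

Let $G$ be definable in a NIP monster model $\C$. By \cite{HP}, $H:=G^{st}$ is normal. Stability of $G/H$ means that $(a_i,b_j)$ and $(a_j,b_i)$ have the same type whenever $(a_i,b_i)_{i<\omega}$ is indiscernible and $a_i\in G/H$. By Ramsey's theorem and compactness, this implies:
\begin{itemize}
\item[$(\dagger)$] for a definable $V\supseteq H$, there are no arbitrarily long sequences of points $x_i\in G$ and uniformly definable sets $T_i\subseteq G$ such that $x_j\in T_i$ for $j<i$, and $x_j\notin T_iV$ for $j>i$.
\end{itemize}
Indeed, otherwise there is an indiscernible sequence in which $x_jH$ meets $T_i$ for $j<i$ but not for $j>i$. We use $(\dagger)$ to make the Lie quotients definable.

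\begin{prop}\label{definable}
For each definable $U\supseteq H$ there is a homomorphism $\pi$ from $G$ onto a dense subgroup of a Lie group, with $H\le\ker\pi$, such that:
\begin{enumerate}
\item the preimage of some neighbourhood of the identity is contained in $U$;
\item for each neighbourhood $W$ of the identity, there are a neighbourhood $W'$ and a definable set $P$ with $\pi^{-1}[W']\subseteq P\subseteq\pi^{-1}[W]$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $D$, $f$ and $F$ as in the proofs of Theorems \ref{main} and \ref{local}. Every ball $B_F(r)$ contains a definable superset of $H$. Also, some definable, symmetric, conjugation-invariant $V\supseteq H$ is totally bounded for $\|\cdot\|_F$.

\begin{claim}
Some ball $B_F(r)$ is totally bounded for $\|\cdot\|_F$.
\end{claim}

\begin{proof}[Proof of the claim]
Suppose not. Since $V$ is totally bounded, for each $r$ there is $t>0$ such that no finite number of translates of $B_F(t)V$ covers $B_F(r)$. Fix any $k$. As in Proposition \ref{cover}, choose $r_k\ge t_k\ge r_{k-1}\ge\dots\ge t_1\ge r_0>0$ and $b_{i,s}\in B_F(r_i)$ such that $B_F(kr_{i-1})$ is a finite union of $(F,t_i)$-fine sets, and $b_{i,s'}b_{i,s}^{-1}\notin B_F(t_i)V$ for $s\ne s'$. By Ramsey's theorem, we may assume that for each $i$ one of these fine sets contains all products $b_{1,s_1}\cdots b_{i-1,s_{i-1}}$ with increasing indices.

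Put $b_i:=b_{i,2i}$ and $x:=b_1\cdots b_k$. Let $x_j$ be the same product with $b_j$ replaced by $b_{j,2j+1}$. Choose an instance $A_i$ of $\psi$, of $\|\cdot\|_F$-diameter at most $t_i$, containing the products of the first $i-1$ factors of $x,x_1,\dots,x_k$. Put $T_i:=A_ib_i\cdots b_k\subseteq B_F(t_i)x$.

Then $x_j\in T_i$ for $j<i$. For $j>i$, the element $x_jx^{-1}$ is conjugate to $b_{j,2j+1}b_j^{-1}$, so it lies outside $B_F(t_j)V\supseteq B_F(t_i)V$. Hence $x_j\notin T_iV$. This contradicts $(\dagger)$.
\end{proof}

\begin{claim}
For each $r>0$ there is a definable set between $B_F(r)$ and $B_F(3r)$.
\end{claim}

\begin{proof}[Proof of the claim]
Take an externally definable $O$ between $B_F(r)$ and $B_F(2r)$, and a definable $V'$ with $H\subseteq V'\subseteq B_F(r)$. By Fact \ref{ext}(2), each finite subset of $O$ lies in an instance $T\subseteq O$ of a fixed formula. Choose recursively such instances $T_i\supseteq\{x_j:j<i\}$, and points $x_i\in O\setminus\bigcup_{j\le i}T_jV'$. By $(\dagger)$, at some stage there is no such $x_i$. Then $\bigcup_{j\le i}T_jV'$ is the required set.
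\end{proof}

By the first claim, the $\|\cdot\|_F$-completion $\widehat G$ is locally compact. Choose a compact normal subgroup $K$, contained in the ball of radius $1/10$, with $\widehat G/K$ a Lie group. Let $\pi\colon G\to\widehat G/K$ be the induced map. The preimage of the $1/10$-neighbourhood of $K$ lies in $B_F(1/5)\subseteq\{f>0\}\subseteq U$, which gives (1).

Since $K$ is compact, the preimage of its $r/4$-neighbourhood is covered by finitely many sets $gB_F(r)$ with $\iota(g)$ within $r$ of $K$. Replace $B_F(r)$ here by the set from the second claim. The resulting union is definable and lies in the preimage of the $4r$-neighbourhood of $K$. This gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Fix a definable $U\supseteq H$, and let $\pi\colon G\to L$ be given by Proposition \ref{definable}. Note that $G^{st,0}$ is the intersection of the definable subgroups containing $H$.

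(1) Take a relatively compact $W$ with $\pi^{-1}[W]\subseteq U$, and $P$ as in Proposition \ref{definable}(2). Then $H\subseteq P\cap P^{-1}\subseteq U$, and finitely many translates of $P\cap P^{-1}$ cover its square.

(2) The Lie group $L$ has finite exponent, so it is discrete. Taking $W=\{e\}$, we see that $\ker\pi$ is a definable subgroup between $H$ and $U$.

(3) Let $L^\circ$ be the identity component. The group $\ker\pi$ is $\bigwedge$-definable, and $\pi^{-1}[L^\circ]/\ker\pi$ is bounded. As in Corollary \ref{vee}, this quotient is centralized by $G^{00}=G$. Choose $W\subseteq L^\circ$ containing no nontrivial subgroup, take $P$ as in Proposition \ref{definable}(2), and put
$$Z:=\{x\in G:[x,g]\in P\text{ for all }g\in G\}.$$
For $x\in Z$, the map $g\mapsto\pi([x,g])$ has values in the centre of $\pi[G]$, so it is a homomorphism. Its image lies in $W$ and is therefore trivial. Thus the definable set $Z$ is the preimage of the centre of $\pi[G]$. It is a subgroup containing $H$, and hence $G^{st,0}\le Z$. So $[G^{st,0},G]\subseteq\ker\pi\subseteq U$. As $U$ was arbitrary, $[G^{st,0},G]\le G^{st}$.
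\end{proof}

\end{document}
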